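\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tr}{\operatorname{tr}}
\allowdisplaybreaks

\begin{document}
\title{Hydrodynamics from the Einstein Equations:\\ Large-Data Convergence of Anti-de Sitter Black Branes to Bjorken Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A basic prediction of holography is that a boost-invariant black hole in five-dimensional anti-de Sitter space eventually behaves, at infinity, like an expanding viscous fluid, however far from equilibrium it starts. The evidence has come from formal series and numerical simulations. We prove the prediction for all smooth data with the symmetries of Bjorken flow that contain a trapped surface. The solution exists for all future time, and its energy density obeys Bjorken's $\tau^{-4/3}$ law. Moreover, the whole hydrodynamic gradient expansion is a true asymptotic expansion, whose first correction corresponds to $\eta/s=1/4\pi$. More generally, in every dimension at least four, we prove long-time existence for translation-invariant, twist-free vacuum black holes driven by a time-dependent boundary metric that produces no logarithmic terms. They converge to a static black brane if the boundary shear and finitely many of its derivatives are square integrable. No smallness or polarization is assumed. The proof treats the shape of the symmetry orbits as a wave map, and combines a scale-invariant monotonicity formula with a relative mass estimate near infinity.
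\end{abstract}

\tableofcontents

\section{Introduction}

One of the best known claims about the Einstein equations with negative cosmological constant is that their black hole solutions behave like fluids at late times. The standard test case is Bjorken's model of a heavy-ion collision \cite{Bj}. Conformal infinity is the wedge of Minkowski space with metric
\begin{equation}\label{milne}
-d\tau^2+\tau^2dx_1^2+dx_2^2+dx_3^2,
\end{equation}
and the five-dimensional vacuum spacetime is invariant under translations in $x_1,x_2,x_3$, the first of which is a boost. Janik and Peschanski \cite{JP} argued that the energy density $\varepsilon(\tau)$ read off at infinity must decay like $\tau^{-4/3}$, as that of a perfect conformal fluid does. This grew into the prediction that
\begin{equation}\label{prediction}
\varepsilon(\tau)\sim\frac{r_+^4}{\tau^{4/3}}\Big(1-\frac{2}{3r_+\tau^{2/3}}+\sum_{j\ge2}\frac{\varepsilon_j}{(r_+\tau^{2/3})^j}\Big),
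\end{equation}
where the $\varepsilon_j$ are universal and the initial state survives only through the number $r_+>0$. The first correction \cite{Ja} encodes the ratio $\eta/s=1/4\pi$ of viscosity to entropy density \cite{PSS}.

The formal series is well understood. It was constructed in ingoing null coordinates in \cite{HLSSV,KMNO}, shown to be regular at every order in \cite{KMNO}, and computed to order $240$ in \cite{HJW2}, where it was found numerically to diverge. Simulations by Chesler and Yaffe \cite{CY2} and by Heller, Janik and Witaszczyk \cite{HJW1} indicate that solutions far from equilibrium approach it. This phenomenon is called \emph{hydrodynamization}. Its counterpart for a static boundary is called \emph{isotropization} \cite{CY1}.

The rigorous results concern short times or small data. Local existence with prescribed conformal infinity is due to Friedrich \cite{Fr} in four dimensions, and was studied in higher dimensions by Enciso and Kamran \cite{EK}. Holzegel and Smulevici \cite{HS} proved the stability of Schwarzschild--AdS for the spherically symmetric Einstein--Klein--Gordon system. The closest work to ours is that of Dunn and Warnick \cite{DW}. They proved the toroidal analogue, and deduced the asymptotic stability of the four-dimensional black brane under small vacuum perturbations that keep the tori rectangular. In both stability theorems the boundary is static. To our knowledge, no solution had been proved to satisfy \eqref{prediction}.

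In this article we prove \eqref{prediction} for data of any size containing a trapped surface. We deduce it from a long-time existence theorem and a final state theorem for a class of time-dependent homogeneous boundaries in all dimensions. The main difficulty is that such a boundary does work on the spacetime. The Hawking mass is then infinite at infinity, and no conservation law limits the growth of the black hole. We show first that the total dissipation outside the horizon is at most \emph{logarithmic} in the horizon radius. We show next that, at the scale of a large horizon, the boundary forcing is small by a \emph{power} of that radius. Together these facts bound the horizon, and the rest follows from this bound.

Several of the tools are borrowed. The wave map structure goes back to the study of Gowdy spacetimes \cite{Go,Ri}. Subtracting a reference map and weighting by the square root of the orbit area, as we do in Section \ref{sec:rel}, is done for zero cosmological constant in \cite{BR}. The Bondi formulation with radial averages follows Christodoulou \cite{Ch}, the use of a renormalized Hawking mass as an energy follows \cite{HS,DW}, and the gain of damping under transversal differentiation is the red-shift effect of Dafermos and Rodnianski \cite{DR}.

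\section{Homogeneous black branes and their global properties}\label{sec:set}

\subsection{The evolution equations.}

Fix $n\ge2$. We study solutions of $\mathrm{Ric}(g)=-(n+1)g$ in dimension $n+2$ of the form
\begin{equation}\label{metric}
g=z^{-2}\big(-hG\,dv^2-2h\,dv\,dz+\gamma_{ij}\,dx^idx^j\big),\qquad\det\gamma=1 .
\end{equation}
Here $x$ ranges over $\R^n$ or a torus, and $h>0$, $G$ and $\gamma$ are smooth functions of $(v,z)$ up to conformal infinity $z=0$, where $h=G=1$. The boundary metric $-dv^2+\gamma(v,0)$ is prescribed. The level sets of $v$ are ingoing null hypersurfaces and $r=1/z$ is the area radius. By the Raychaudhuri equation $r$ is concave in the affine parameter of the ingoing rays, hence monotone, so \eqref{metric} is equivalent to the affine gauge of \cite{CY1,CY2}. The static \emph{black brane} of radius $r_+$ has $h=1$, $\gamma$ constant and
\[
G=G_+:=1-(r_+z)^{n+1}.
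\]

Write $\gamma=e^Te$, where $\det e=1$, $e_v=\frac12e\gamma^{-1}\gamma_v$ on $z=0$, and $e_z=\frac12e\gamma^{-1}\gamma_z$. Then
\[
e_ze^{-1}=P,\qquad e_ve^{-1}=V-A,
\]
with $P,V$ symmetric and trace-free and $A$ antisymmetric. Put $Q=2V-GP$ and $\ip XY=\tr XY^T$. We call $b(v)=V(v,0)$ the \emph{boundary shear}. Define the Hawking mass and its flux by
\[
m=z^{-n-1}\Big(1-\frac Gh\Big),\qquad J=\frac{|Q|^2-G^2|P|^2}{2hz^n}.
\]
The Einstein equations are equivalent to
\begin{align}
2P_v+2[A,P]&=(GP+Q)_z,\label{eP}\\
zQ_z&=\tfrac n2(Q-GP),\label{eQ}\\
A_z&=\tfrac12[Q,P],\label{eA}\\
h_z&=-\tfrac zn|P|^2h,\label{eh}\\
zG_z&=(n+1)(G-h),\label{eG}\\
n\,m_v&=J,\label{em}
\end{align}
and the boundary conditions are $h=G=1$, $A=0$, $P=Q=b$ at $z=0$.

Indeed, \eqref{eP} and \eqref{eA} are the integrability conditions for $e$. If $\nabla$ and the indices $a,b$ refer to the two-dimensional quotient, then $R_{ai}=0$ and
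\begin{align*}
R^i{}_j&=-r^{-n}\nabla^a\big(r^{n-1}r_a\delta^i_j+\tfrac12r^n(\gamma^{-1}\gamma_a)^i{}_j\big),\\
R_{ab}&=-\tfrac nr\nabla_a\nabla_br-\tfrac14\tr(\gamma^{-1}\gamma_a\gamma^{-1}\gamma_b)+(\text{Gauss curvature})\,g_{ab}.
\end{align*}
The trace of the first line gives \eqref{eG}. Its trace-free part is a wave map equation into $SL(n,\R)/SO(n)$, the hyperbolic plane if $n=2$, and gives \eqref{eQ}. The trace-free part of the second line, evaluated on $(\partial_z,\partial_z)$ and $(\partial_v,\nabla r)$, gives \eqref{eh} and \eqref{em}. What is left of $\mathrm{Ric}+(n+1)g$ has the form $fg_{ab}$, and the Bianchi identity yields $f\,dr=0$.

Two identities will be used repeatedly. From \eqref{eh} and \eqref{eG},
\begin{equation}\label{mz}
n\,m_z=-z^{-n}G|P|^2/h.
\end{equation}
Next, if $2X_v+2[A,X]=(GX+Y)_z+f_1$ and $zY_z=\frac n2(Y-GX)+zf_2$, then
\begin{equation}\label{star}
G\,\partial_v\frac{|X|^2}{z^n}+\partial_z\frac{|Y|^2-G^2|X|^2}{2z^n}
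=\frac{\ip Y{f_2}+G\ip X{f_1+f_2}}{z^n}.
\end{equation}
Taking $(X,Y)=(P,Q)$ and differentiating \eqref{mz} in $v$, we see that \eqref{eP}--\eqref{eG} imply
\begin{equation}\label{constraint}
\partial_z\big(h(n\,m_v-J)\big)=0.
\end{equation}

\subsection{The expansion at infinity and the Kasner boundaries.}\label{sec:bdry}

Let $X_{[j]}$ be the coefficient of $z^j$ in the Taylor series of $X$. Equations \eqref{eP}, \eqref{eQ} and \eqref{eG} give
\begin{gather*}
(j+1)V_{[j+1]}=P_{[j]}'+[A,P]_{[j]},\qquad (n-j)(GP)_{[j]}=(n-2j)V_{[j]},\\
(n+1-j)G_{[j]}=(n+1)h_{[j]}.
\end{gather*}
Together with \eqref{eA} and \eqref{eh}, these determine $P,Q$ through order $n-1$, $V,A,G$ through order $n$, and $h$ through order $n+1$, as universal polynomials in $b$ and its derivatives. They also require
\begin{equation}\label{unob}
V_{[n]}=0,\qquad h_{[n+1]}=0 .
\end{equation}
We call $b$ \emph{unobstructed} if \eqref{unob} holds for all $v$. This is necessary for a solution to be smooth up to $z=0$. It holds in the following cases.

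\smallskip\noindent
(a) \emph{Static boundaries}, $b=0$.

\smallskip\noindent
(b) \emph{Every smooth $b$, if $n$ is even.} For $n=2$ the recursion gives $P_{[1]}=A_{[1]}=0$, and \eqref{unob} follows. In general, Fefferman and Graham \cite[Chapter 4]{FG} show that any metric $g_0$ of odd dimension and any signature extends to a unique formal even series $g_\zeta$ for which $\zeta^{-2}(d\zeta^2+g_\zeta)$ is Einstein to infinite order. By uniqueness it inherits the symmetries $x\mapsto\pm x+\text{const}$. A Borel sum of it can therefore be put in the form \eqref{metric} and solves our equations to infinite order at $z=0$, which implies \eqref{unob}.

\smallskip\noindent
(c) \emph{Kasner boundaries, for every $n$.} If $\sum p_i=\sum p_i^2=1$, the Kasner metric $-d\tau^2+\sum\tau^{2p_i}dx_i^2$ is Ricci flat. Hence
\begin{equation}\label{exact}
\zeta^{-2}\Big(-d\tau^2-2\,d\tau\,d\zeta+\sum(\tau+\zeta)^{2p_i}dx_i^2\Big)
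\end{equation}
is an exact solution. It has the form \eqref{metric}, smoothly up to $z=0$, with
\begin{equation}\label{kasner}
z=\frac{\zeta}{(\tau+\zeta)^{1/n}},\qquad v=\frac{n\,\tau^{1-1/n}}{n-1},\qquad b=\frac Bv,\qquad B=\frac{\operatorname{diag}(np_i-1)}{n-1}.
\end{equation}
Note that $|B|^2=n/(n-1)$. Bjorken's boundary \eqref{milne} is the case $n=3$, $p=(1,0,0)$.

\smallskip
From now on $b$ is unobstructed. Let $\bar P$ be the Taylor polynomial of degree $n-1$ given by the recursion, and $\bar A,\bar G,\bar h$ those of degree $n$. Put $\bar Q=\sum_{j<n}Q_{[j]}z^j-(\bar G\bar P)_{[n]}z^n$. By \eqref{unob},
\begin{equation}\label{res}
\begin{aligned}
2\bar P_v+2[\bar A,\bar P]-(\bar G\bar P+\bar Q)_z&=z^nR_1,&\qquad \bar A_z-\tfrac12[\bar Q,\bar P]&=z^nR_3,\\
z\bar Q_z-\tfrac n2(\bar Q-\bar G\bar P)&=z^{n+1}R_2,& \bar h_z+\tfrac zn|\bar P|^2\bar h&=z^{n+1}R_4,
\end{aligned}
\end{equation}
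and $z\bar G_z=(n+1)(\bar G-\bar h)$. All these quantities are polynomials in $z,b,\dots,b^{(n)}$, and $b^{(n)}$ can occur only in $R_1$. Set
\[
\beta(v)=\sum_{j=0}^n|b^{(j)}(v)|.
\]
For bounded $\beta$, the functions $\bar P,\bar Q,R_1,R_2$ are $O(\beta)$, and $\bar G-1,\bar h-1,\bar A,R_3,R_4$ are $O(\beta^2)$, together with their $z$-derivatives. Every smooth solution has the form
\begin{equation}\label{split}
P=\bar P+z^nU,\quad Q=\bar Q+z^nW,\quad G=\bar G+z^{n+1}\Gamma,\quad h=\bar h+z^{n+2}\Theta .
\end{equation}
We call $M(v)=-\Gamma(v,0)$ its \emph{mass}.

The pair $(U,M)$ determines everything else on a slice. Let $I_\mu f(z)=\int_0^1t^\mu f(tz)\,dt$ and $Z=GU+z\Gamma\bar P$. Then \eqref{eQ}--\eqref{eG} are equivalent to
\begin{equation}\label{radial}
\begin{gathered}
h=\exp\Big(-\frac1n\int_0^zs|\bar P|^2ds-\frac{z^{n+2}}nI_{n+1}\big(2\ip{\bar P}U+z^n|U|^2\big)\Big),\\
\Gamma=-M-(n+1)zI_0\Theta,\qquad W=-I_{n/2-1}\big(\tfrac n2Z+zR_2\big),\\
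A=\bar A+z^{n+1}I_n\big(\tfrac12[W,P]+\tfrac12[\bar Q,U]-R_3\big).
\end{gathered}
\end{equation}
Since $\frac nz(Z+W)=-2W_z-2R_2$, equation \eqref{eP} becomes
\begin{equation}\label{eU}
2U_v=Z_z-W_z-2[A,U]-2z^{-n}[A-\bar A,\bar P]-R_1-2R_2 .
\end{equation}
By \eqref{constraint}, equation \eqref{em} holds if and only if the coefficient of $z^{n+1}$ in the smooth function $z^{n+1}(n\,m_v-J)$ vanishes. As $W=-U$ at $z=0$, this condition reads
\begin{equation}\label{eM}
M'=-\tfrac2n\ip b{U(v,0)}+R_5,
\end{equation}
where $R_5=O(\beta^2)$ is a polynomial in $b,\dots,b^{(n)}$. The Einstein equations are thus equivalent to \eqref{eU} and \eqref{eM}.

In Bjorken's case $M$ is related to the energy density as follows. The metric \eqref{exact} is then anti-de Sitter space. With $s=\zeta/\tau$ it has $G=(1+\frac43s)(1+s)^{-4/3}$ and $z=\tau^{2/3}s(1+s)^{-1/3}$, so its mass is $\frac19\tau^{-8/3}$ by Lagrange inversion. We define
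\begin{equation}\label{eps}
\varepsilon(\tau)=\tau^{-4/3}M\big(\tfrac32\tau^{2/3}\big)-\tfrac19\tau^{-4}.
\end{equation}
By \eqref{split}, $\zeta^2g$ differs from its anti-de Sitter value by $\zeta^4(\varepsilon\,d\tau^2+\text{a trace-free spatial tensor})+O(\zeta^5)$. The Fefferman--Graham gauge is restored by $\zeta\mapsto\zeta(1-\varepsilon\zeta^4/8)$ and an $O(\zeta^5)$ shift of the time $\tau+\zeta$. The time-time component of the $\zeta^4$ coefficient is then $\frac34\varepsilon$. So $\varepsilon$ is the holographic energy density of \cite{dHSS}, up to a constant factor.

\subsection{Global properties of the apparent horizon.}

The equations are invariant under the scaling
\begin{equation}\label{scaling}
(P,Q,A,h,G)(v,z)\mapsto(\lambda P,\lambda Q,\lambda A,h,G)(\lambda v,\lambda z),\qquad b(v)\mapsto\lambda b(\lambda v).
\end{equation}
The barred quantities transform in the same way, $M$ is multiplied by $\lambda^{n+1}$, and the Kasner shears $B/v$ are unchanged. We may therefore place the inner edge of the data at $z=1$. Outgoing light rays satisfy $dz/dv=-G/2$, and an orbit is trapped exactly where $G<0$.

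\begin{proposition}\label{prop:hor}
Consider a smooth solution on $\mathcal I\times[0,1]$, where $\mathcal I$ is an interval with minimum $v_0$, and suppose $G(v_0,1)<0$. Then, for all $v\in\mathcal I$, the following hold.
\begin{enumerate}
\item $G(v,1)<0$, and $G(v,\cdot)$ has exactly one zero $z_H(v)\in(0,1)$, which is smooth in $v$.
\item The functions $h$ and $G$ are non-increasing in $z$. With $\rho=1/z_H$, we have $-\rho^{n+1}\le G\le h\le1$.
\item With the subscript $H$ denoting evaluation at $z_H$,
\begin{gather}
\rho'=\frac{|Q_H|^2}{2n(n+1)h_H},\label{area}\\
Q(z)=(\rho z)^{n/2}Q_H+\frac n2\int_z^{z_H}\Big(\frac zs\Big)^{n/2}(GP)(s)\,\frac{ds}s.\label{Qrep}
\end{gather}
\end{enumerate}
\end{proposition}

\begin{proof}
The claims on $h$ follow from \eqref{eh}. By \eqref{em}, $f=(G/h)(v,1)$ satisfies $f'\le h|P|^2f^2/2n$, so it stays negative. By \eqref{eG}, $(z^{-n-1}G)_z=-(n+1)z^{-n-2}h<0$. Hence the zero is unique and simple, and
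\[
G(z)=(n+1)z^{n+1}\int_z^{z_H}h(s)s^{-n-2}ds .
\]
This gives the bounds on $G$, and then $G_z\le0$ by \eqref{eG}. At $z_H$ we have $m=\rho^{n+1}$ and $m_z=0$, so \eqref{em} gives \eqref{area}. Integrating \eqref{eQ} gives \eqref{Qrep}.
\end{proof}

In particular no boundary condition is needed at $z=1$, and no signal from the region $z\ge z_H(v)$ reaches infinity.

The remaining sections are arranged as follows. Section \ref{sec:main} states the results and Section \ref{sec:loc} constructs local solutions. Section \ref{sec:area}, the core of the article, bounds the horizon radius $\rho$. Section \ref{sec:high} controls all derivatives and proves long-time existence. Sections \ref{sec:conv} and \ref{sec:hydro} determine the final state and the late-time expansion.

\section{Statements of the main results}\label{sec:main}

\subsection{Data and norms.}

Let $b$ be a smooth unobstructed boundary shear on $[v_0,\infty)$. By \emph{trapped data} we mean a smooth function $U(v_0,\cdot)$ on $[0,1]$, with values in the symmetric trace-free matrices, and a number $M(v_0)$, such that \eqref{split} and \eqref{radial} give $G(v_0,1)<0$. Every profile $U(v_0,\cdot)$ can be combined with every negative value of $G(v_0,1)$, by choosing $M(v_0)$.

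Norms are taken in $z\in[0,1]$ at fixed $v$, and $\norm\cdot$ is the $L^2$ norm. Unless stated otherwise, positive constants $c,C$ may depend on $n$, $b$, the data and the number of derivatives involved, but not on $v$.

\subsection{Statements on the long-time existence and the final state.}

\begin{theorem}[Long-time existence]\label{th:global}
For all trapped data there is a unique smooth solution of \eqref{eP}--\eqref{em} on $[v_0,\infty)\times[0,1]$ with boundary shear $b$.
\end{theorem}

Thus no singularity is ever visible from infinity, which is weak cosmic censorship in this class. In even spacetime dimensions the theorem applies to every smooth $b$.

\begin{theorem}[Convergence to a black brane]\label{th:final}
Suppose also that $\beta\in L^2\cap L^\infty([v_0,\infty))$. Then $\rho$ increases to a finite limit $r_+$, $M\to r_+^{n+1}$, and $(P,Q,A,h,G)\to(0,0,0,1,G_+)$ in $C^\infty([0,1])$. For every $j$,
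\begin{equation}\label{rate}
\norm{P(v)}_{C^j}^2\le C\Big(e^{-c(v-v_0)}+\beta(v)^2+\int_{v_0}^ve^{-c(v-s)}\beta(s)^2ds\Big).
\end{equation}
\end{theorem}

In the coordinates $e(v_1,0)x$, the metric on $v_1\le v\le v_1+1$ therefore tends to the black brane as $v_1\to\infty$. If $b$ vanishes for large $v$, then $M$ is eventually constant and the convergence is exponential. This is isotropization for large data.

\subsection{Statements on the hydrodynamic expansion.}

\begin{theorem}[Gradient expansion]\label{th:hydro}
Let $b=B/v$ be a Kasner shear \eqref{kasner}. There are numbers $c_1,c_2,\dots$, depending only on $n$ and $B$, with $c_1=-2/(n-1)$, such that for all trapped data at any $v_0>0$ and every $L\ge1$,
\begin{equation}\label{Mexp}
M(v)=r_+^{n+1}\Big(1+\sum_{j=1}^{L-1}\frac{c_j}{(r_+v)^j}\Big)+O(v^{-L}).
\end{equation}
The derivative $M'$ has the termwise differentiated expansion. Also $P$ has an asymptotic expansion in powers of $1/v$ in every $C^j$ norm, beginning with
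\begin{equation}\label{Pexp}
P=\frac Bv\,\frac{1-(r_+z)^n}{1-(r_+z)^{n+1}}+O(v^{-2}).
\end{equation}
\end{theorem}

For Bjorken flow the pressures are $\mathcal P_L=-\varepsilon-\tau\varepsilon'$ and $\mathcal P_T=\varepsilon+\frac12\tau\varepsilon'$, and the temperature $T$ is defined by $\varepsilon=(\pi T)^4$. Substituting \eqref{Mexp} into \eqref{eps} gives the result announced in the introduction.

\begin{corollary}[Hydrodynamization]\label{cor}
For the boundary \eqref{milne} and all trapped data, the asymptotic expansion \eqref{prediction} holds to every order, with coefficients $\varepsilon_j$ independent of the data. Moreover
\[
\frac{\mathcal P_T-\mathcal P_L}{\varepsilon/3}=\frac{2}{\pi\tau T}+O\big((\tau T)^{-2}\big).
\]
\end{corollary}

The leading term is the Navier--Stokes value $8(\eta/s)/\tau T$ with $\eta/s=1/4\pi$. Rotational symmetry in $(x_2,x_3)$ is not required. The trapping hypothesis cannot simply be dropped, since anti-de Sitter space has $\varepsilon=0$. We make no claim about the formation of the first trapped surface, or about obstructed boundaries in odd dimensions, such as the five-dimensional quenches of \cite{CY1,CY2} while they are switched on.

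\section{Proof of the short-time existence}\label{sec:loc}

\begin{proposition}\label{prop:loc}
Trapped data have a unique smooth solution on a maximal strip $[v_0,v_*)\times[0,1]$. If $v_*<\infty$, then $|M|+\norm U_{C^j}$ is unbounded for some $j$.
\end{proposition}

\begin{proof}
Call a function an \emph{expression} if it is obtained from $U$, $M$ and fixed smooth functions of $(v,z)$ by finitely many compositions with smooth maps and averages $I_\mu$, $\mu\ge0$. By \eqref{radial}, the functions $\Theta,\Gamma,\Gamma_z,G,G_z,W$ and $z^{-n}(A-\bar A)$ are expressions. Since $\partial_zI_\mu=I_{\mu+1}\partial_z$, equation \eqref{eU} has the form
\[
2U_v=GU_z+\tfrac n2I_{n/2}(GU_z)+F,
\]
with $F$ an expression.

For $k\ge k_1:=12n+6$ we use the norms $|U|_k=\norm U_{C^0}+\sup z^{6n}|\partial_z^kU|$, and likewise $|U|_{k-1}$. Integration from $z=1$ shows that $|U|_k$ controls $\sup z^{6n}|\partial_z^jU|$ for $j\le k$, and that $|U|_{k-1}$ controls the $C^{\lfloor k/2\rfloor+1}$ norm. In a product of derivatives of total order at most $k+1$, at most one factor has order above $\lfloor k/2\rfloor+1$. Hence any expression satisfies $|F|_k\le C(1+|U|_k)$, where $C$ depends on a bound for $|M|+|U|_{k-1}$. It is also Lipschitz in $(U,M)$ on bounded sets of $|U|_k+|M|$.

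Start with $(U^0,M^0)$ equal to the data. Define $M^{i+1}$ by inserting $U^i$ in \eqref{eM}, and $U^{i+1}$ by
\[
2U_v^{i+1}=G^iU_z^{i+1}+\tfrac n2I_{n/2}(G^iU_z^i)+F^i,
\]
both with the given data. As long as $G^i(v,1)<0$, the backward characteristics $dz/dv=-G^i/2$ stay in $[0,1]$, because $G^i(v,0)=1$. This transport equation then has a unique smooth solution.

Apply $\partial_z^k$. Up to terms with at most $k$ derivatives on each factor, the nonlocal term is $\frac n2I_\mu(f_z)$, where $f=G^i\partial_z^kU^i$ and $\mu=k+n/2$. We have
\[
zI_\mu(f_z)=f-\mu I_{\mu-1}f,\qquad \mu/(\mu-6n)\le2,\qquad |G^i-1|\le Cz .
\]
So $y=z^{6n}|\partial_z^kU^{i+1}|$ satisfies, along characteristics,
\[
2\frac{dy}{dv}\le-\frac{6n}z\Big(y-\frac14|U^i|_k\Big)+C\big(1+|U^i|_k+|U^{i+1}|_k\big).
\]
The singular term is negative whenever $y>\frac14|U^i|_k$. Put $\nu_i(v)=\sup_{[v_0,v]}|U^i|_k$. Adding the direct estimate for $\norm{U^{i+1}}_{C^0}$, we obtain
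\begin{equation}\label{iter}
\nu_{i+1}(v)\le|U(v_0)|_k+\tfrac14\nu_i(v)+C\int_{v_0}^v(1+\nu_i+\nu_{i+1}),
\end{equation}
where $C$ depends only on $k$ and on bounds for $|M^i|$, $|U^i|_{k-1}$ and $|U^{i+1}|_{k-1}$.

For $k=k_1$, a continuity argument gives bounds uniform in $i$ on a short interval. Since $U^i_v$ and $(M^i)'$ are then bounded, the interval can be chosen so that $G^i(v,1)<0$ for all $i$. Induction on $k$, using \eqref{iter} with an exponential weight in $v$, gives uniform bounds for all $k$ on the same interval.

The differences $U^{i+1}-U^i$ obey the same inequality, with zero data and with the constant $1$ replaced by $|M^i-M^{i-1}|$. So the iterates converge in every norm to a solution, which is smooth by the equation. The same inequality for the difference of two solutions gives uniqueness.

Finally, suppose $v_*<\infty$ and all the stated norms are bounded. By the equations the solution extends smoothly to $v=v_*$. It is trapped there by Proposition \ref{prop:hor}, so it can be continued.
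\end{proof}

\section{Proof of the bound on the horizon radius}\label{sec:area}

In this section and the next we fix a solution with trapped data on $[v_0,v_*)$, where $v_*\le\infty$, and assume
\begin{equation}\label{ass}
\beta\in L^2\cap L^\infty([v_0,v_*)).
\end{equation}
This is automatic if $v_*<\infty$.

\subsection{A monotonicity formula outside the horizon.}

Equations \eqref{eP}, \eqref{eQ} and \eqref{eG} give
\begin{equation}\label{key}
2\partial_v(z|P|^2)=(zG|P|^2)_z-(n+1)h|P|^2+n\ip PQ .
\end{equation}
The energy $\int z|P|^2dz$ is scale invariant and needs no renormalization. Its flux through $z=0$ vanishes for every $b$.

\begin{lemma}[Monotonicity]\label{lem:mono}
Let $E_0=\int_0^{z_H}z|P|^2dz$ and $D_0=\int_0^{z_H}h|P|^2dz$. Then
\begin{equation}\label{mono}
2E_0'\le-(n+1)D_0+n\int_0^{z_H}\ip PQ\,dz\le-D_0+n^3\frac{\rho'}\rho .
\end{equation}
Consequently,
\begin{equation}\label{log}
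\int_{v_0}^v\int_0^{z_H}\big(h|P|^2+|Q|^2\big)\,dz\,dv\le C\big(1+\log\rho(v)\big).
\end{equation}
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{key}, since $zG$ vanishes at both endpoints and $z_H'\le0$. For $z\le s\le z_H$ we have $0\le G(s)\le\sqrt{h(z)h(s)}$ and $h(z)\ge h_H$. Let $f=\sqrt h\,|P|$ on $[0,z_H]$, extended by zero. By \eqref{Qrep},
\[
\frac{|Q(z)|}{\sqrt{h(z)}}\le(\rho z)^{n/2}\frac{|Q_H|}{\sqrt{h_H}}+\frac n2\int_1^\infty t^{-n/2-1}f(tz)\,dt .
\]
The $L^2$ norm of $f(t\,\cdot)$ is $t^{-1/2}\sqrt{D_0}$. Minkowski's inequality and \eqref{area} give
\begin{equation}\label{QL2}
\norm{h^{-1/2}Q}_{L^2(0,z_H)}\le\sqrt{2n\rho'/\rho}+\frac n{n+1}\sqrt{D_0}.
\end{equation}
The middle expression in \eqref{mono} is therefore at most
\[
-\frac{2n+1}{n+1}D_0+n\sqrt{2n\rho'/\rho}\,\sqrt{D_0}\le-\frac32D_0+\frac12D_0+n^3\frac{\rho'}\rho .
\]
Integrating \eqref{mono}, and using \eqref{QL2} and $\rho>1$, gives \eqref{log}.
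\end{proof}

\subsection{A change of scale and the relative mass estimate.}\label{sec:rel}

\begin{proposition}\label{prop:rho}
There is $\lambda>0$ such that $\rho\le1/\lambda$ and $\norm P_{L^2(0,\lambda)}\le\lambda^{-1/2}$ on $[v_0,v_*)$.
\end{proposition}

\begin{proof}
\noindent 1. \emph{Rescaling.} Apply \eqref{scaling} with a small $\lambda$. For the rest of the proof all quantities are the rescaled ones, and norms are over the rescaled interval $[0,1]$. By \eqref{ass},
\begin{equation}\label{small}
\sup\beta\le C\lambda,\qquad\int\beta^2dv\le C\lambda .
\end{equation}
Here and below $C$ is independent of $\lambda$, and $\lesssim$ hides constants depending only on $n$. We may assume $\beta\le1$.

Fix a cutoff $\chi(z)$ equal to $1$ on $[0,\frac12]$ and to $0$ near $z=1$. Replace $\bar P,\bar Q$ by $\chi\bar P,\chi\bar Q$. Then \eqref{res} still holds, with new remainders of the same sizes. Put
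\[
\tilde P=P-\bar P,\qquad\tilde Q=Q-\bar Q,\qquad p=z^{-n/2}\tilde P,\qquad q=z^{-n/2}\tilde Q,
\]
and define $\tilde A,\tilde G,\tilde h$ as the corresponding differences. By \eqref{split}, $p$ and $q$ are $O(z^{n/2})$. The relative mass is
\[
\mathcal E=n\,m(v,1)+\int_0^1\frac Gh|p|^2dz .
\]
At the initial time, $m(\cdot,1)$, $\norm p$ and $\mathcal E$ tend to zero as $\lambda\to0$, while $z_H\to\infty$.

\smallskip\noindent 2. \emph{Bootstrap assumptions.} Consider an initial time interval on which
\begin{equation}\label{boot}
z_H\ge1,\qquad m(v,1)+\norm p^2\le\tfrac14 .
\end{equation}
By \eqref{mz}, $m(v,1)\ge\rho^{n+1}>0$. For small $\lambda$ we have $\norm P\le\frac35$, so $h\ge\frac45$ on $[0,1]$. Also $G\ge G(1)=h(1)(1-m(v,1))\ge\frac12$ there. Thus
\begin{equation}\label{coer}
\rho^{n+1}+\norm p^2\le m(v,1)+\norm p^2\le2\mathcal E .
\end{equation}
Let $\xi=\norm P+\norm Q+\beta$, so that $\norm{\tilde P}+\norm{\tilde Q}\lesssim\xi$. The left side of \eqref{log} is scale invariant, and the original horizon radius is at most $1/\lambda$. Hence, on our interval,
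\begin{equation}\label{xi}
\int\xi^2dv\le C(1+|\log\lambda|).
\end{equation}

\smallskip\noindent 3. \emph{The error terms.} By \eqref{eh} and \eqref{res},
\[
\tilde h_z+\tfrac zn|\bar P|^2\tilde h=-\tfrac zn(|P|^2-|\bar P|^2)h-z^{n+1}R_4 .
\]
Cauchy--Schwarz then gives $|\tilde h(z)|\lesssim\int_0^zs^{n+1}|p|^2ds+\beta z^{(n+3)/2}$. Since $z\tilde G_z=(n+1)(\tilde G-\tilde h)$,
\[
\tilde G(z)=z^{n+1}\tilde G(1)+(n+1)z^{n+1}\int_z^1s^{-n-2}\tilde h\,ds .
\]
Using Fubini's theorem on the first part of the bound for $\tilde h$, and $n\ge2$ on the second, we find
\begin{equation}\label{Gt}
|\tilde G|+z|\tilde G_z|\lesssim z^{n+1}+\beta z^{(n+3)/2}.
\end{equation}

The pair $(\tilde P,\tilde Q)$ satisfies the hypotheses of \eqref{star} with
\[
f_1=(\tilde G\bar P)_z-2[\tilde A,\bar P]-z^nR_1,\qquad f_2=-\frac n{2z}\tilde G\bar P-z^nR_2 .
\]
By \eqref{Gt}, $|f_2|\lesssim\beta z^n+\beta^2z^{n/2}$. Therefore $zq_z=-\frac n2Gp+z^{1-n/2}f_2$ has $L^2$ norm $\lesssim1$, and Hardy's inequality gives
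\begin{equation}\label{q}
\norm q+\sup\sqrt z\,|q|\lesssim\norm{zq_z}+\norm q_{L^2(1/2,1)}\lesssim1+\xi .
\end{equation}
Next, $\tilde A_z=\frac12[Q,\tilde P]+\frac12[\tilde Q,\bar P]-z^nR_3$, so
\[
|\tilde A|\lesssim z^{n/2}\big(\norm Q\norm p+\beta\norm q+\beta^2\big)\lesssim z^{n/2}\xi .
\]
Altogether,
\begin{equation}\label{f}
|f_1|+|f_2|\lesssim\beta z^n+\beta\xi z^{n/2}.
\end{equation}

\smallskip\noindent 4. \emph{The derivative of $\mathcal E$.} Let $\tilde J=(|q|^2-G^2|p|^2)/2h$. We combine \eqref{star} with \eqref{eh} and with $(G/h)_v=-z^{n+1}J/n$, which is \eqref{em}. The result is
\[
\partial_v\Big(\frac Gh|p|^2\Big)+\tilde J_z=\frac zn\big(\tilde J|P|^2-J|\tilde P|^2\big)+\frac{\ip{\tilde Q}{f_2}+G\ip{\tilde P}{f_1+f_2}}{hz^n}.
\]
Now $\tilde J=0$ at $z=0$ and $\tilde J=J=n\,m_v$ at $z=1$. So $\mathcal E'$ is the integral of the right side. By \eqref{q} and \eqref{f}, the last term contributes $\lesssim\beta\xi(1+\xi)$.

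In the first term, the parts containing $G$ cancel, and so do the parts that are quartic in $(\tilde P,\tilde Q)$:
\begin{align*}
z\big|\tilde J|P|^2-J|\tilde P|^2\big|
&=\frac{z^{1-n}}{2h}\big||\tilde Q|^2|P|^2-|Q|^2|\tilde P|^2\big|\\
&\lesssim\beta z|q||p|\big(|\tilde P|+|\tilde Q|\big)+\beta^2\big(|p|^2+|q|^2\big).
\end{align*}
By \eqref{q}, its integral is $\lesssim\beta\xi(1+\xi)+\beta^2(1+\xi)^2$. Since $\beta\le\min(1,\xi)$, we conclude that
\[
\mathcal E'\lesssim\beta\xi+\beta\xi^2 .
\]

\smallskip\noindent 5. \emph{Conclusion.} By \eqref{small} and \eqref{xi}, $\mathcal E$ exceeds its initial value by at most
\[
C\lambda^{1/2}(1+|\log\lambda|)^{1/2}+C\lambda(1+|\log\lambda|),
\]
whatever the length of the interval. Fix $\lambda$ so small that $\mathcal E\le1/16$. Then \eqref{coer} strictly improves both inequalities in \eqref{boot}, which therefore hold at all times. Undoing the scaling in $z_H\ge1$ and $\norm P\le1$ proves the proposition.
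\end{proof}

\subsection{The basic energy estimate across the horizon.}

We now know that $G$ is bounded and that $\rho'\ge0$ is integrable. Define
\[
\omega=\min\{1,(\rho z)^{-2n-1}\},\quad E=\int_0^1\omega z|P|^2dz,\quad a=\norm P,\quad D=a^2+|Q(v,1)|^2 .
\]
Note that $c\le\omega\le1$, $\omega_v\le0$ and $E\le a^2$.

\begin{lemma}\label{lem:E}
The functions $E$ and $a$ are bounded, and $h\ge h_*$ for some constant $h_*>0$. Moreover
\begin{equation}\label{Eineq}
E'\le-ca^2+C\rho',\qquad D\le C(a^2+\rho'),\qquad\int_{v_0}^{v_*}D\,dv<\infty .
\end{equation}
\end{lemma}

\begin{proof}
Multiply \eqref{key} by $\omega$ and integrate. The boundary term at $z=1$ is non-positive, and the region $z\le z_H$ is handled by \eqref{mono}. Thus
\[
2E'\le-D_0+n^3\frac{\rho'}\rho+\int_{z_H}^1\omega\Big(-(2n+1)|G||P|^2-(n+1)h|P|^2+n|P||Q|\Big)dz .
\]
Let $f=|G|^{1/2}|P|$ on $[z_H,1]$, extended by zero. Since $|G|$ increases on this interval, \eqref{Qrep} gives
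\[
|Q(z)|\le C|Q_H|+|G(z)|^{1/2}\,\frac n2\int_0^1t^{-n/2-1}f(tz)\,dt .
\]
In $L^2(z^{-2n-1}dz)$ the dilation $f\mapsto f(t\,\cdot)$ has norm $t^n$, and $\frac n2\int_0^1t^{n/2-1}dt=1$. So the second part of $Q$ contributes at most $n\int_{z_H}^1\omega|G||P|^2$, and is absorbed. Using $|Q_H|^2\le C\rho'$, we obtain
\begin{equation}\label{Epre}
E'\le-c\int_0^1h|P|^2dz+C\rho'+C\sqrt{\rho'E}.
\end{equation}

We have no lower bound for $h$ yet. However, \eqref{eh} gives
\[
\int_0^1h|P|^2dz\ge n\big(1-h(v,1)\big)\ge n(1-e^{-E/n})\ge c\min(1,E).
\]
Writing $E=\min(1,E)\max(1,E)$ in the last term of \eqref{Epre} and using Young's inequality, we get $E'\le C\rho'(1+E)$. Hence $E$ is bounded, and $h\ge h_*$ by \eqref{eh}. Together with Proposition \ref{prop:rho}, this also bounds $a$.

The first inequality of \eqref{Eineq} now follows from \eqref{Epre}, and the second from \eqref{Qrep}. Integrating them gives the third.
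\end{proof}

\section{Proof of the long-time existence}\label{sec:high}

We pass from the $L^2$ bound directly to derivatives of high order, with the help of a weight that is damped as waves approach infinity. In this section $\partial=\partial_z$. For $k\ge2n$ let
\[
\alpha=1/\pi,\qquad\sigma=\alpha\big(k+\tfrac12\big),\qquad N=\sup_zz^\sigma|\partial^kP| .
\]
We will use that $\alpha$ is irrational and that $\sigma\le\frac12(k-\frac n2)$. At a time when $P\not\equiv0$, put
\[
\delta=\Big(\frac a{a+N}\Big)^{1/(k+1/2)},\qquad\ell(z)=\delta z^\alpha\le1 .
\]
Then
\begin{equation}\label{ell}
z^\sigma a\,\ell^{-k-1/2}=a+N,\qquad z^\sigma a\,\ell^{-k+1/2}\le\delta(a+N).
\end{equation}

\subsection{Interpolation and coefficient estimates.}

\begin{lemma}\label{lem:int}
For $0\le j\le k$ we have $|\partial^jP|\le Ca\,\ell^{-j-1/2}$. Furthermore, $\norm P_{C^j}\le C(a+N)$ if $j<k-\sigma$, and $a\le\theta N+C_\theta\sqrt E$ for every $\theta>0$.
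\end{lemma}

\begin{proof}
The case $j=k$ follows from \eqref{ell}. Let $z_\delta=\delta^{1/(1-\alpha)}$. For $z\ge z_\delta$ we have $\ell(z)\le z$, and the claim follows from the usual inequality
\[
|\partial^jP|\le C\big(\ell^{-j-1/2}\norm P+\ell^{k-j}\sup|\partial^kP|\big)
\]
on the interval $[z-\ell(z)/2,z]$. For $z<z_\delta$, use downward induction on $j$ and integrate from $z_\delta$. This works because $\ell$ is increasing and $\int_0^{z_\delta}dz/\ell=1/(1-\alpha)$.

In particular $|\partial^iP(1)|\le C(a+N)$ for $i\le k$, and Taylor's formula at $z=1$ gives the $C^j$ bound. Finally, splitting the integral at $z=t$ gives $a^2\le Ct(a+N)^2+CE/t$. Taking $t$ small proves the last claim.
\end{proof}

\begin{lemma}\label{lem:ode}
Let $\mu$ and $s>0$ be rational, and let $f$ be smooth on $[0,1]$ with $zf_z-\mu f=\phi$. If $|\partial^j\phi|\le S\ell^{-j-s}$ for $j\le k$, then $|\partial^jf|\le C(S+|f(1)|)\ell^{-j-s}$ for $j\le k$.
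\end{lemma}

\begin{proof}
We have $(z^{j-\mu}\partial^jf)_z=z^{j-\mu-1}\partial^j\phi$. By induction on $j$ this gives the claim at $z=1$. If $j-\mu<\alpha(j+s)$, integrate from $z=1$. If $j-\mu>\alpha(j+s)$, integrate from $z=0$. Equality is impossible because $\alpha$ is irrational.
\end{proof}

\begin{proposition}[Coefficient estimates]\label{prop:coef}
We have $|G_z|\le C$ and
\[
|\partial^jG|\le C+Ca^2\ell^{1-j}\quad(2\le j\le k+1),\qquad|\partial^jA|\le CD\ell^{-j}\quad(1\le j\le k).
\]
\end{proposition}

\begin{proof}
Since $a$ is bounded, \eqref{eh} and Lemma \ref{lem:int} give inductively $|\partial^jh|\le C\ell^{-j}$. So $\phi=\frac{n+1}nh|P|^2$ satisfies $|\partial^j\phi|\le Ca^2\ell^{-j-1}$ for $j\le k$.

The function $Y=G_z/z-G_z(1)z^{n-1}$ is smooth, because $G_{[1]}=0$, and $G_z(1)$ is bounded by \eqref{eG}. Differentiating \eqref{eG} gives
\[
zY_z-(n-1)Y=\phi,\qquad Y(1)=0,\qquad G_{zz}=nY+nG_z(1)z^{n-1}+\phi .
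\]
Thus $z|Y|\le\int_0^1\phi\le Ca^2$, which bounds $G_z$. Lemma \ref{lem:ode} with $s=1$ bounds the higher derivatives of $G$.

It follows that $|\partial^j(GP)|\le Ca\,\ell^{-j-1/2}$. Applied to \eqref{eQ}, Lemma \ref{lem:ode} gives $|\partial^jQ|\le C\sqrt D\,\ell^{-j-1/2}$. The estimate for $A$ now follows from \eqref{eA}.
\end{proof}

\subsection{The higher order estimate and the end of the proof.}

\begin{proposition}\label{prop:high}
For every sufficiently large $k$ there is a bounded, locally Lipschitz function $\mathcal Y(v)$, comparable to $N^2+E$, such that
\begin{equation}\label{Y}
\mathcal Y'\le-c\,\mathcal Y+C\rho'
\end{equation}
almost everywhere. Moreover $\norm P_{C^j}^2\le C\mathcal Y$ for $j<k-\sigma$.
\end{proposition}

\begin{proof}
By \eqref{eP}, $w=\partial^kP$ satisfies $2w_v+2[A,w]=Gw_z+(k+1)G_zw+\partial^{k+1}Q+\mathcal R$, where
\[
\mathcal R=\sum_{j=2}^{k+1}\binom{k+1}j\partial^jG\,\partial^{k+1-j}P-2\sum_{j=1}^k\binom kj[\partial^jA,\partial^{k-j}P].
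\]
Lemma \ref{lem:int}, Proposition \ref{prop:coef} and \eqref{ell} give
\begin{equation}\label{R}
z^\sigma|\mathcal R|\le C_k(\delta+D)(a+N),\qquad z^\sigma|\partial^k(GP)|\le N\sup|G|+C_k\delta(a+N).
\end{equation}
Differentiating \eqref{eQ} $k$ times, we find
\[
z\partial^{k+1}Q=-\big(k-\tfrac n2\big)\partial^kQ-\tfrac n2\partial^k(GP),\qquad\partial^kQ=-\tfrac n2I_{k-n/2-1}\partial^k(GP).
\]
For the norm $\sup z^\sigma|\cdot|$, this average has operator norm at most $(k-\frac n2-\sigma)^{-1}\le2(k-\frac n2)^{-1}$. Therefore
\begin{equation}\label{Qtop}
z^{\sigma+1}|\partial^{k+1}Q|\le C_0N+C_k\delta(a+N),\qquad C_0=\tfrac{3n}2\sup_{v,z}|G| .
\end{equation}

The constant $C_0$ does not depend on $k$, whereas the damping grows with $k$. Indeed, by \eqref{eG} and $G\le h$,
\begin{equation}\label{damp}
-\sigma G+(k+1)zG_z=-\sigma h-\big((k+1)(n+1)-\sigma\big)(h-G)\le-\sigma h_* .
\end{equation}
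Take $k$ so large that $\sigma h_*\ge C_0+2$. The function $y=z^{2\sigma}|w|^2$ satisfies
\[
y_v=\tfrac12Gy_z+\big(-\sigma G+(k+1)zG_z\big)\frac yz+z^{2\sigma}\ip w{\partial^{k+1}Q+\mathcal R}.
\]
Suppose $N^2=\max_zy$ is positive and differentiable at $v$. Its derivative equals $y_v$ at any maximum point $z\in(0,1]$. There $Gy_z\le0$, also when $z=1$, since $G(v,1)<0$. By \eqref{R}--\eqref{damp},
\[
(N^2)'\le\frac Nz\big(-2N+C_k\delta(a+N)\big)+C_kDN(a+N).
\]
By Lemma \ref{lem:int} we can choose $K$ so large that $N^2\ge KE$ implies $a\le N$ and $2C_k\delta\le1$. At such times $(N^2)'\le(-1+2C_kD)N^2$.

At the other times we use \eqref{Eineq}. In both cases, $\mathcal N=\max(N^2,KE)$ satisfies
\[
\mathcal N'\le(-c+CD)\mathcal N+C\rho'
\]
almost everywhere. This includes the set where $\mathcal N=0$, on which $\mathcal N'=0$ almost everywhere. Since $D$ and $\rho'$ are integrable, $\mathcal N$ is bounded. Hence $\mathcal N'\le-c\mathcal N+C(a^2+\rho')$. By \eqref{Eineq}, $\mathcal Y=\mathcal N+C_1E$ satisfies \eqref{Y} if $C_1$ is large. The last assertion follows from Lemma \ref{lem:int}.
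\end{proof}

\begin{proof}[Proof of Theorem \ref{th:global}]
Suppose the maximal solution has $v_*<\infty$. Then \eqref{ass} holds. Since $k-\sigma\to\infty$ with $k$, Proposition \ref{prop:high} bounds $P$ in every $C^j$. As $\bar P$ is the Taylor polynomial of $P$,
\begin{equation}\label{UP}
\norm U_{C^j}\le C\norm P_{C^{j+n}}.
\end{equation}
The mass is bounded as well, by \eqref{radial} and the bound on $G(v,1)$. This contradicts Proposition \ref{prop:loc}.
\end{proof}

\section{Proof of the convergence to a black brane}\label{sec:conv}

Convergence follows at once from \eqref{Y}. To obtain a rate, we cancel the term $\rho'$ against the derivative of the mass remaining outside the horizon.

\begin{proof}[Proof of Theorem \ref{th:final}]
Now \eqref{ass} holds with $v_*=\infty$. So $\rho$ has a finite limit $r_+>1$, and \eqref{Y} shows that $P\to0$ in every $C^j$. Since $\beta\in L^2$, we have $b^{(j)}\to0$ for $j<n$. By \eqref{UP} and \eqref{radial}, $M$ is bounded, and $Q$, $A$, $h-1$ and $G-(1-Mz^{n+1})$ tend to zero in $C^\infty$. Evaluating the last function at $z_H$ gives $M\to r_+^{n+1}$.

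Fix $j$, and take $k$ large with $k-\sigma>j+n$, so that $\norm P_{C^j}^2+\norm U_{C^0}^2\le C\mathcal Y$. Let $\Delta=M-\rho^{n+1}$. Integrating \eqref{mz} gives
\[
n\,m(z)=n\rho^{n+1}+\int_z^{z_H}\frac Gh\Big(s^n|U|^2+2\ip{\bar P}U+s^{-n}|\bar P|^2\Big)ds .
\]
Compare the constant terms in the expansions of both sides as $z\to0$. On the left it is $nM+O(\beta^2)$, by \eqref{split}. On the right, $G|\bar P|^2/h$ is $O(\beta^2)$ in $C^n$ and $z_H$ is bounded below, so the last summand contributes $O(\beta^2)$. Hence
\[
n\Delta=\int_0^{z_H}\frac Ghs^n|U|^2ds+O\big(\beta^2+\beta\sqrt{\mathcal Y}\big),
\]
and the integral lies between $0$ and $C\mathcal Y$. On the other hand, \eqref{eM} and $\rho>1$ give
\[
\Delta'\le-\rho'+C\big(\beta^2+\beta\sqrt{\mathcal Y}\big).
\]
Let $\Phi=\mathcal Y+C_2\Delta$, where $C_2$ is the coefficient of $\rho'$ in \eqref{Y}. By Young's inequality,
\[
\tfrac12\mathcal Y-C\beta^2\le\Phi\le C(\mathcal Y+\beta^2),\qquad\Phi'\le-c\,\mathcal Y+C\beta^2 .
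\]
Thus $\Phi'\le-c\,\Phi+C\beta^2$ with new constants, and \eqref{rate} follows.
\end{proof}

\section{Proof of the hydrodynamic expansion}\label{sec:hydro}

\subsection{Decay for the linearized equation.}

The linearization of \eqref{eU} at $b=0$, $U=0$, $M=r_+^{n+1}$ is $U_v=\mathcal LU$, where
\[
\mathcal LU=\tfrac12\big(1+\tfrac n2I_{n/2}\big)\partial_z(G_+U).
\]
For $r_+>1$, the iteration of Section \ref{sec:loc} defines a global flow $e^{t\mathcal L}$ on $C^\infty([0,1])$, because its constants no longer depend on the solution.

\begin{lemma}\label{lem:lin}
For every $j$ there are $k,c,C$, depending only on $j,n,r_+$, such that $\norm{e^{t\mathcal L}U}_{C^j}\le Ce^{-ct}\norm U_{C^k}$. In particular, $\mathcal L$ is injective on $C^\infty([0,z_1])$ for every $z_1>1/r_+$.
\end{lemma}

\begin{proof}
For a solution of the linear equation put $P=z^nU$ and $Q=-\frac n2z^nI_{n/2-1}(G_+U)$. Then \eqref{eP}, \eqref{eQ} and \eqref{eG} hold with $A=0$, $h=1$ and $G=G_+$. So do \eqref{Qrep} and \eqref{key}, with $\rho=r_+$.

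Repeat the derivation of \eqref{mono} and \eqref{Epre}, keeping $|Q_H|^2$ instead of converting it into $\rho'$. This gives $E'\le-ca^2+C|Q_H|^2$. In the proof of Proposition \ref{prop:high}, we now have $A=0$ and $|\partial^jG|\le C$, so the terms containing $D$ are absent. We obtain $\mathcal N'\le-c\mathcal N+C|Q_H|^2$, with constants independent of the solution.

By \eqref{star}, the energy $\Delta=\int_0^{z_H}z^nG_+|U|^2dz$ satisfies $\Delta'=-\frac12r_+^n|Q_H|^2$. Also $0\le\Delta\le C\mathcal N$ for large $k$. Hence $\mathcal N+C\Delta$ decays exponentially for a suitable $C$, and Lemma \ref{lem:int} and \eqref{UP} give the estimate. An element of the kernel of $\mathcal L$ is a stationary solution, so it vanishes. Other intervals reduce to $[0,1]$ by scaling.
\end{proof}

\subsection{The expansion to all orders and its first coefficient.}

\begin{proof}[Proof of Theorem \ref{th:hydro}]
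\noindent 1. \emph{The equations.} Let $u=1/v$. Since $\beta=O(u)$, Theorem \ref{th:final} applies. Put $\mu=M-r_+^{n+1}$. The barred quantities are polynomials in $u$ and $z$, and \eqref{eU}, \eqref{eM} take the form
\begin{equation}\label{sys}
U_v=\mathcal LU+f(u,U,\mu),\qquad\mu'=-\tfrac2nu\ip B{U(v,0)}+\kappa u^{n+2}.
\end{equation}
Here $\kappa$ depends only on $n$ and $B$, and the power $n+2$ is dictated by scaling. The map $f$ is built from smooth compositions, averages and one derivative. So it is smooth from $\R\times C^{j+1}\times\R$ to $C^j$, for every $j$. Since $f(0,0,\mu)=0$ and $\mathcal L$ is the linearization, the first derivatives of $f$ in $U$ and $\mu$ vanish at the origin.

\smallskip\noindent 2. \emph{Existence of the expansion.} We claim that for every $L\ge1$,
\begin{equation}\label{ind}
(U,\mu)=\sum_{i=1}^{L-1}u^i\big(U^{(i)},\mu^{(i)}\big)+O(u^L)\qquad\text{in every }C^j,
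\end{equation}
with smooth coefficients. For $L=1$ this follows from \eqref{rate}, \eqref{UP} and integration of $\mu'=O(u^2)$ from infinity.

Assume \eqref{ind}. By Step 1, an error $O(u^L)$ in $(U,\mu)=O(u)$ changes $f$ by $O(u^{L+1})$. So Taylor's formula gives, along the solution,
\[
f=\sum_{i=1}^Lu^if^{(i)}+O(u^{L+1})\qquad\text{in every }C^j,
\]
where $f^{(i)}$ depends only on the coefficients of index less than $i$. Now use Duhamel's formula,
\[
U(v)=e^{(v-v_0)\mathcal L}U(v_0)+\int_0^{v-v_0}e^{t\mathcal L}f(v-t)\,dt .
\]
By Lemma \ref{lem:lin}, the first term and the range $t\ge v/2$ are exponentially small. For $t\le v/2$, expand each $(v-t)^{-i}$ in powers of $t/v$. The integrals $\int_0^\infty t^le^{t\mathcal L}f^{(i)}dt$ converge in $C^\infty$, so $U$ has an expansion with error $O(u^{L+1})$. By \eqref{sys}, $\mu'$ then has an expansion that starts at $u^2$ and has error $O(u^{L+2})$. Integrating from infinity proves \eqref{ind} for $L+1$, and also the assertion about $M'$.

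\smallskip\noindent 3. \emph{Universality.} By \eqref{sys}, $U_v$ has an asymptotic expansion, which must be the termwise derivative of that of $U$. With $U^{(0)}=0$, we therefore have
\[
\mathcal LU^{(i)}=-(i-1)U^{(i-1)}-f^{(i)},\qquad i\mu^{(i)}=\tfrac2n\ip B{U^{(i)}(0)}-\kappa\,\delta_{i,n+1}.
\]
These relations restrict to any smaller interval $[0,z_1]$ with $z_1>1/r_+$. By Lemma \ref{lem:lin} they determine the coefficients there. Thus $\mu^{(i)}$ depends only on $n$, $B$ and $r_+$, and not on the data or on the position of the inner edge. The scaling \eqref{scaling} then forces $\mu^{(i)}=c_ir_+^{n+1-i}$, which is \eqref{Mexp}.

\smallskip\noindent 4. \emph{The viscous term.} Let $P^{(1)},Q^{(1)}$ be the coefficients of $u$ in $P,Q$. At order $u$, \eqref{eP} and the boundary conditions give $G_+P^{(1)}+Q^{(1)}=2B$. Then \eqref{eQ} reads $zQ^{(1)}_z=n(Q^{(1)}-B)$. Hence $Q^{(1)}=B+z^nX$ and $G_+P^{(1)}=B-z^nX$ for a constant matrix $X$. Evaluating at $z=1/r_+$ gives $X=r_+^nB$, which proves \eqref{Pexp}. In particular $U^{(1)}(0)=-r_+^nB$, and
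\[
c_1=-\frac2n|B|^2=-\frac2{n-1}.\qedhere
\]
\end{proof}

\end{document}
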